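\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\ee}{\mathrm e}
\newcommand{\hf}{\tfrac12}
\newcommand{\I}{\mathcal I}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\negl}{\mathrm{negl}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\title[Universality of the TSRM]{Universality of the ``true'' self-repelling
motion for walks with finite-range Gibbsian self-interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider nearest-neighbor walks on $\Z$ which interact with the gradient of
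their own edge local time through a finite-range energy. We assume that the
energy is a bounded perturbation of a uniformly convex one of quadratic growth,
and that it has no preferred slope. We prove that every such walk, started from
zero local time and rescaled by $n^{2/3}$, converges to the ``true''
self-repelling motion of T\'oth and Werner. The range and the strength of the
interaction are arbitrary, and the rule need not be linear or monotone. The
local time profiles of these walks are not Markov chains. Our main tool is a
conditional entropy estimate which restores the Markov property, far from
equilibrium, up to a stretched exponential error.
\end{abstract}

\maketitle

\section{Introduction and the main result}

Let $(X_t)_{t\in\Z_+}$ be a nearest-neighbor walk on $\Z$ with $X_0=0$. We
identify an edge with its midpoint $e\in\Z+\hf$. Write $\ell_t(e)$ for the
number of crossings of $e$ and $L(t,x)$ for the number of visits to $x$ up to
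time $t$, and let
\[
 \eta_t(x)=\ell_t(x+\hf)-\ell_t(x-\hf).
\]
Fix an integer $r\ge1$ and a function $V:\R^{r+1}\to\R$, and consider the formal
energy $H(\eta)=\sum_xV(\eta(x),\dots,\eta(x+r))$. The walks studied here move
according to the rule
\begin{equation}\label{rule}
 \frac{P(X_{t+1}=X_t+1\mid X_0,\dots,X_t)}{P(X_{t+1}=X_t-1\mid X_0,\dots,X_t)}
 =\exp\big(H(\eta_t-\delta_{X_t})-H(\eta_t+\delta_{X_t})\big).
\end{equation}
The difference in the exponent is a finite sum. We make two assumptions.
\begin{enumerate}[label=(A\arabic*)]
\item $V=V_0+V_1$, where $V_1$ is bounded and $V_0$ is a $C^2$ function whose
Hessian has all its eigenvalues in a fixed compact subset of $(0,\infty)$.
\item The stationary Gibbs measure $\mu$ of $H$ on configurations
$\zeta\in(2\Z)^\Z$ satisfies $E_\mu[\zeta(0)]=0$.
\end{enumerate}
The measure $\mu$ exists and is unique by Lemma~\ref{gibbs}. In particular, (A2)
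holds whenever the rule is left-right symmetric or $V$ is even. The class
contains the following models.
\begin{itemize}
\item[--] The choice $H=\frac\beta4\sum_x\eta(x)^2$ gives T\'oth's ``true''
self-avoiding walk (TSAW) with bond repulsion \cite{Toth}, a variant of the
model of Amit, Parisi and Peliti \cite{APP}.
\item[--] The choice $H=\frac12\sum_{x,y}\alpha(x-y)\eta(x)\eta(y)$, with
$\alpha$ even and finitely supported, gives the linearly self-interacting walks
of Erschler, T\'oth and Werner \cite{ETW}. If the symbol $\hat\alpha$ is
strictly positive, then the Fej\'er--Riesz factorization of $\hat\alpha-c$, for
a small $c>0$, puts $H$ in the form (A1).
\end{itemize}

T\'oth \cite{Toth} proved a Ray--Knight theorem for the TSAW and found the
exponent $2/3$. T\'oth and Werner \cite{TW} constructed the ``true''
self-repelling motion (TSRM), and Newman and Ravishankar \cite{NR} obtained it
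as the limit of a lattice-filling model. Kosygina and Peterson \cite{KP} proved
that the TSAW converges to it. Their method of inverting a joint Ray--Knight
theorem was made general in \cite{KMMP}; see also \cite{Yu} for polynomial
repulsion. In the walks to which these works apply, a step from $x$ depends only
on the earlier steps from $x$. This makes the local time profile a Markov chain
in space, and the Ray--Knight theorems are derived from that chain.

The Markov property is lost as soon as the walk looks beyond its two adjacent
edges. Erschler, T\'oth and Werner \cite{ETW} asked whether the TSRM is
nevertheless the limit of such walks. They found a stationary Gibbs measure for
positive definite $\alpha$. For the four-edge interaction $\alpha(0)=a+b$,
$\alpha(\pm1)=a$, they conjectured convergence when $-b/3<a<b$, that is, when
$\hat\alpha>0$. The closest results that we know for models without the Markov
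property are the bounds of order $t^{5/4}$ and $t^{3/2}$ on the variance of
stationary Brownian polymers in \cite{TTV}, which hold in the sense of Laplace
transforms. Our main result answers the question of \cite{ETW} for the whole
class \eqref{rule}.

\begin{theorem}\label{main}
Assume \textup{(A1)} and \textup{(A2)}. Let $\mathfrak X$ be the TSRM and
$\mathfrak H$ its local time at its current position. Then
$\sigma^2=\sum_xE_\mu[\zeta(0)\zeta(x)]$ lies in $(0,\infty)$, and for the walk
\eqref{rule} started from $\ell_0\equiv0$,
\[
 \left(\frac{X_{\fl{\cdot\,n}}}{\sigma^{-2/3}n^{2/3}},\
 \frac{L(\fl{\cdot\,n},X_{\fl{\cdot\,n}})}{\sigma^{2/3}n^{1/3}}\right)
 \underset{n\to\infty}{\Longrightarrow}(\mathfrak X,\mathfrak H)
\]
in the Skorokhod topology on $D([0,\infty))^2$.
\end{theorem}

\begin{remark}
There is no restriction on the size of $V_1$, so the interaction may be strongly
attractive for moderate gradients. The theorem does not cover symbols with
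zeros. In particular it does not cover the site repulsion of \cite{APP}, which
is the boundary case $a=b$ above. That model has an additional conservation law,
and Lemma~\ref{local} below fails for it.
\end{remark}

The proof has three parts. First, in suitable variables the walk is a sequence
of two-point heat-bath updates. We use this to balance the entropy of a block of
gradients, conditioned on the entire profile to its right, against its
dissipation. An exact pairing of leftward and rightward crossings bounds the
entropy flux at the ends of the block by the dissipation near them. It follows
that, well above the initial profile, the local time is very close to a sum of
Gibbs variables and can be restarted.

Second, this says nothing close to the initial profile, where the walk could a
priori escape while leaving only a thin layer behind. We exclude this with rare
microscopic traps, whose effect is carried up to large scales. Third, we obtain
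only the separate laws of the left and right halves of a profile, but we show
that these determine all joint laws. The limit therefore does not depend on $V$,
and \cite{KP} identifies it.

Balancing entropy dissipation against boundary flux goes back to Holley and
Stroock \cite{HS} and Fritz \cite{Fritz}; it gives exponential ergodicity of
some cellular automata in \cite{MST}. The view of self-repelling walks as lifted
Markov chains appears in \cite{Maggs,EL}. Brownian motions reflected and
absorbed on a barrier, and their duality, are studied in \cite{TW,STW,Mar}. The
passage from profiles and merge points to paths follows the idea of
\cite{KP,KMMP}.

Section~\ref{prelim} states the approximate Markov property,
Proposition~\ref{restart}, and a one-sided Ray--Knight theorem,
Theorem~\ref{RK}. Section~\ref{proofmain} deduces Theorem~\ref{main} from the
latter. These two results are proved in Sections~\ref{entropy}
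and~\ref{boundary}. The appendices contain the estimates on $\mu$ and an a
priori bound on the gradients.

\section{Preliminaries and the one-sided Ray--Knight theorem}\label{prelim}

Constants $c,C>0$ depend only on $V$ and may change from line to line.

\subsection{Properties of the TSRM}
We use the following facts from \cite{TW}; see also \cite[Section 2.1]{KP}. The
process $\mathfrak X$ and its local time $\mathfrak L(t,x)$ are continuous, and
$\mathfrak H(t)=\mathfrak L(t,\mathfrak X(t))$. For $z=(x,h)$ with $h>0$ let
$\mathfrak t_z=\inf\{t:\mathfrak L(t,x)>h\}$. For fixed $z$, almost surely,
$(\mathfrak X,\mathfrak H)(\mathfrak t_z)=z$, the time $\mathfrak t_z$ is the
integral of the profile $\mathfrak L(\mathfrak t_z,\cdot)$, and
$\mathfrak t_{(x,\cdot)}$ is continuous at $h$. The extreme positions of
$\mathfrak X$ between two such times are the points where the two profiles
merge.

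If $z$ ranges over a dense set, then the times $\mathfrak t_z$ are dense in
$\R_+$. Indeed, the region between the profiles at two different times has a
nonempty interior.

\subsection{The Gibbs measure}
We call the variables $\zeta(x)$ \emph{spins}. For an edge $e$ let $\xi_e$ be
the vector of the $r$ spins immediately to its right. The norm $|\cdot|$ is the
maximum norm. For an interval $I$ let $\mu_I^\xi$ be the Gibbs measure on
$(2\Z)^I$ given the values $\xi$ of the $r$ spins on each side of $I$. The
\emph{Gibbs walk} from $(a,k)$ is $Z(g)=k+\sum_{a<x<g}\zeta(x)$, indexed by
edges $g\ge a$, where $\zeta$ has law $\mu$.

\begin{lemma}\label{gibbs}
\begin{enumerate}[label=\textup{(\alph*)}]
\item $H$ has a unique stationary Gibbs measure $\mu$, and $(\xi_e)$ is a Markov
chain under it. We have $E_\mu[\ee^{c\zeta(0)^2}]<\infty$. Every configuration
on an interval $I$ has probability at least
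$\exp(-C\sum_{x\in I}(1+\zeta(x)^2))$.
\item Conditioning on $\xi_e=\xi$ changes the law of the spins to the right of
$e+m$ by at most $\exp(C+C|\xi|^2-cm)$ in total variation. The same bound holds
for the spins of $I$ at distance at least $m$ from its left end, when
$\mu_I^\xi$ is compared with $\mu$ conditioned on the right half of $\xi$.
\item Uniformly in $I$ and $\xi$, writing $\zeta^x=\zeta-2\delta_x$,
\[
 \Var_{\mu_I^\xi}(F)\le C|I|^C\sum_{x\in I}\sum_\zeta
 \min\{\mu_I^\xi(\zeta),\mu_I^\xi(\zeta^x)\}\,(F(\zeta)-F(\zeta^x))^2 .
\]
\item We have $0<\sigma^2<\infty$, and the Gibbs walk satisfies the invariance
principle with variance $\sigma^2$.
\item Fix $C_*$. If $B$ is large, $m=\lceil B^9\rceil$ and
$|\xi|,|\xi'|\le C_*B$, then
\[
 \mu\Big(\xi_{e+m}=\xi',\ \sum_{e<x<e+m}\zeta(x)=0,\
 \max_{e<x<e+m}|\zeta(x)|\le B^2\ \Big|\ \xi_e=\xi\Big)\ge B^{-5}\mu(\xi').
\]
\end{enumerate}
\end{lemma}

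The proof is in Appendix~\ref{appA}.

\subsection{Walks in a box}
We work in a finite interval of sites, called the \emph{box}. The walk is
reflected at the two end sites. At interior sites it follows \eqref{rule}, with
$\eta$ replaced by $0$ at all non-interior sites. We allow an arbitrary initial
state $(X_0,\ell_0)$.

The $i$-th step from $x$ goes to the right if an independent uniform variable
$U(x,i)$ is less than the probability of that step. We shall sometimes
\emph{freeze}, that is, condition on, the variables $U(x,i)$ with $i\le\nu(x)$.
Then $(X_t,\ell_t)$ is still a Markov chain, and its transition probabilities at
$x$ depend only on the local times within distance $r+\hf$ of $x$.

The next lemma is proved in Appendix~\ref{appB}. In it, more generally, any
predictably chosen $\nu(x)$ of the steps from $x$ may disobey the rule.

\begin{lemma}\label{apriori}
There are $\theta>1$ and $C_*$ such that the following holds in every box. Let
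$B\ge C_*$, let $I$ be an interval of at most $\ee^B$ interior sites, and
suppose that $|\eta_0(y)|+\nu(y)\le B\theta^{\dist(y,I)}$ for all interior $y$.
Then, with probability at least $1-\ee^{-cB^2}$, we have
$\max_{x\in I}|\eta_t(x)|\le C_*B-1$ for as long as at least one edge adjacent
to a site of $I$ has been crossed at most $\ee^{2B}$ times since time $0$.
\end{lemma}

Take $I$ to be the whole interior and let $B\to\infty$. We see that every edge
of the box is crossed infinitely often, and that the time of its $k$-th crossing
has all moments.

\subsection{Discrete curves and the approximate Markov property}
Assume from now on that $\ell_0(e)$ is odd exactly for the edges between $0$ and
$X_0$, as it is in any state reached from the zero state. A \emph{point} is a
pair $(e,k)$ with $k>\ell_0(e)$, where $k$ is odd if $e>0$ and even if $e<0$.
The crossing which brings $\ell(e)$ to $k$ is then a rightward one. Let
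$\tau(e,k)$ be its time, and define the \emph{curve} from $(e,k)$ by
\[
 \Phi_{e,k}(e)=k,\qquad \Phi_{e,k}(g)=\ell_{\tau(e,k)}(g)+1\quad(g>e).
\]
For $g>e$ this is the index of the next crossing of $g$, and until that crossing
nothing changes to the right of $g$. Hence a curve which passes through a point
continues as the curve from that point. Curves are nondecreasing in $k$.

To the right of $X_0$, a curve which reaches $\ell_0+1$ stays there. We then say
that it has \emph{died}. This happens at the first edge that the walk has not
crossed.

Our class of rules is invariant under $x\mapsto-x$, and the profile to the left
of $e$ does not change between $\tau(e,k)$ and the next crossing of $e$. So each
statement about curves has a mirror image for the left halves of profiles.

Let $q\ge100$ be a large constant, to be fixed in Section~\ref{entropy}. A point
$(e,k)$ is \emph{$B$-deep} if $e$ is at distance more than $2B^q$ from the
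origin and from the ends of the box, and
\begin{equation}\label{deep}
 B^q\le k-\ell_0(e)\le\ee^B,\qquad
 |\eta_0(y)|+\nu(y)\le B\theta^{(|y-e|-B^q)_+}\quad\text{for all }y.
\end{equation}

\begin{proposition}[Approximate Markov property]\label{restart}
The following holds for all large $B$, uniformly in the box, the initial state
and the frozen variables. Let $Z$ be the Gibbs walk from a $B$-deep point
$(a,k)$. Let $T\le a+\ee^B$ be a stopping time of $Z$ such that $(g,Z(g))$ is
$B$-deep for $a\le g<T$. Then $\Phi_{a,k}$ and $Z|_{[a,T]}$ can be coupled with
a random point $z'$ and a curve $\Phi'$ so that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item given $Z|_{[a,T]}$ and $z'$, the curve $\Phi'$ has the law of $\Phi_{z'}$;
\item with probability at least $1-\ee^{-cB^2}$, the point $z'$ is to the right
of $T$ and within distance $B^{20}$ of $(T,Z(T))$, and $\Phi_{a,k}$ equals $Z$
on $[a,T]$ and equals $\Phi'$ from $z'$ on.
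\end{enumerate}
\end{proposition}

\subsection{The one-sided Ray--Knight theorem}
Let $\lambda$ be a continuous function, $x_0\in\R$, and $z=(x,h)$ with
$h>\lambda(x)$. Let $W$ be a Brownian motion with $W(x)=h$. The
\emph{$(\lambda,x_0)$-line} from $z$ equals
$W(y)+\sup_{x\le s\le y}(\lambda(s)-W(s))_+$ for $x\le y\le x\vee x_0$. After
that it has the increments of $W$ until it meets $\lambda$, and from this
\emph{absorption point} on it equals $\lambda$. Leftward lines are defined
symmetrically. The value of a line at $y\ne x$ has no atom above $\lambda(y)$.

Now start the walk from the zero state in the box $[-n^2,n^2]$, where
$n\to\infty$ is a real parameter. Until it reaches an end of the box it agrees
with the walk on $\Z$. Fix a countable dense set
$\mathcal Z\subset\R\times(0,\infty)$ whose elements have distinct nonzero
abscissas. For $z=(x,h)\in\mathcal Z$ let $\tau^n_z=\tau(e,k)$, where $(e,k)$ is
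a point nearest to $(xn,h\sigma\sqrt n)$. For $o=(0,0)$ let $\tau_o^n=0$. Put
\[
 \Lambda^n_z(y)=\ell_{\tau^n_z}(\fl{yn}+\hf)/(\sigma\sqrt n).
\]
For a limiting family $(\Lambda_z)$, write $z_0\prec z$ if $\Lambda_{z_0}(x)<h$.
Let $\F_{z_0}$ be generated by the set of $z\preceq z_0$ and their profiles.

\begin{theorem}\label{RK}
The profiles $\Lambda_z^n$ are tight for the uniform distance, with continuous
limits and tight supports. Let $(\Lambda_z)$ be a joint subsequential limit, let
$z_0=(x_0,h_0)\in\mathcal Z\cup\{o\}$, and let $z\in\mathcal Z$. On the event
$\{z_0\prec z\}$, given $\F_{z_0}$, the right half of $\Lambda_z$ is a
$(\Lambda_{z_0},x_0)$-line from $z$. The maximum of $X/n$ between $\tau^n_{z_0}$
and $\tau^n_z$ converges, jointly with the profiles, to its absorption point.
The symmetric statements hold for the left half and the minimum.
\end{theorem}

\section{Proof of Theorem~\ref{main}}\label{proofmain}

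By the case $z_0=o$ of Theorem~\ref{RK}, almost surely no $\Lambda_z$ passes
through another element of $\mathcal Z$. Hence $\prec$ is a total order, and it
is the limit of the order of the times $\tau^n_z$. Theorem~\ref{RK} does not
describe the joint law of the two halves of a profile. The next lemma shows that
there is only one possibility.

\begin{lemma}\label{unique}
The law of $(\Lambda_z)_{z\in\mathcal Z}$ depends neither on $V$ nor on the
subsequence.
\end{lemma}

\begin{proof}
Call a function \emph{universal} if it depends on neither. Write $\Lambda_z^-$
for the left half of $\Lambda_z$. Let $z,z_1,\dots,z_k$ have increasing
abscissas, and let $F$ be bounded and measurable. We claim that, on the event
that $z_0$ precedes all these points,
\begin{equation}\label{univ}
 E[F(\Lambda_z^-);\ z\prec z_1,\dots,z\prec z_k\mid\F_{z_0}]
\end{equation}
is a universal function of $\Lambda_{z_0}$.

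We use induction on $k$. The case $k=0$ is Theorem~\ref{RK}. In general,
\eqref{univ} equals
\[
 E[F(\Lambda_z^-)\mid\F_{z_0}]-\sum_{i=1}^k
 E[F(\Lambda_z^-);\ z_i\text{ is the first of }z,z_1,\dots,z_k\mid\F_{z_0}].
\]
In the $i$-th term condition on $\F_{z_i}$. By Theorem~\ref{RK}, this replaces
$F(\Lambda_z^-)$ by a universal function of $\Lambda_{z_i}^-$. The event that
$z_i$ precedes $z,z_1,\dots,z_{i-1}$ is also determined by $\Lambda^-_{z_i}$. So
the $i$-th term has the form \eqref{univ} with $k-i<k$ points on the right, and
the claim follows.

Since $\{z\prec z_i\}=\{\Lambda_z(x_i)<h_i\}$ and $\mathcal Z$ is dense, the
quantities \eqref{univ} determine the conditional law of the whole profile
$\Lambda_z$ given $\F_{z_0}$. To get the joint law of finitely many profiles,
sum over their orders and condition successively. At each stage, the event that
a given point comes next is determined by its own profile.
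\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The TSAW belongs to our class, and our $\sigma$ is twice the constant called
$\sigma$ in \cite{KP}. The joint generalized Ray--Knight theorem of \cite{KP}
states that its rescaled site local time profiles, taken at finitely many
inverse local times, converge jointly and locally uniformly to the corresponding
profiles $\mathfrak L(\mathfrak t_z,\cdot)$.

Up to a bounded error, $L(t,x)$ is the average of the two adjacent edge local
times. So, with probability tending to one, $\tau^n_z$ lies between the inverse
local times of \cite{KP} at $(x,h-\epsilon)$ and $(x,h+\epsilon)$. Letting
$\epsilon\to0$ identifies the limit of $(\Lambda^n_z)$ for the TSAW. By
Lemma~\ref{unique}, for every $V$,
\begin{equation}\label{joint}
 (\Lambda^n_z)_{z\in\mathcal Z}\Longrightarrow
 (\mathfrak L(\mathfrak t_z,\cdot))_{z\in\mathcal Z}.
\end{equation}

Let $(\mathcal X_n,\mathcal H_n)(t)$ be the position of the walk and its local
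time there at time $\fl{t\sigma n^{3/2}}$, divided by $n$ and by $\sigma\sqrt n$
respectively. On this clock, $\tau_z^n$ becomes $\int\Lambda^n_z$. List $o$ and
the first $N$ elements of $\mathcal Z$ in the order of their times, as
$z_i=(x_i,h_i)$, $0\le i\le N$. Let $I_i$ be the range of $\mathcal X_n$ between
the times of $z_i$ and $z_{i+1}$. In that period the local time lies between the
two profiles, so $(\mathcal X_n,\mathcal H_n)$ stays within $\omega_i+o(1)$ of
$z_i$, where
\[
 \omega_i=|I_i|+\sup_{I_i}\big(|\Lambda^n_{z_i}-h_i|+|\Lambda^n_{z_{i+1}}-h_i|\big).
\]

By \eqref{joint} and Theorem~\ref{RK}, the order, the times, the intervals $I_i$
and the errors $\omega_i$ converge jointly to the same quantities for the TSRM.
In particular, the step process which equals $z_i$ in the $i$-th period
converges. For the TSRM the times are dense and $\mathfrak X,\mathfrak L$ are
continuous. So, as $N\to\infty$, the last time tends to infinity, and the errors
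of the periods meeting a fixed bounded time interval tend to $0$ uniformly.
Therefore $(\mathcal X_n,\mathcal H_n)\Rightarrow(\mathfrak X,\mathfrak H)$.
Replacing $n$ by $(n/\sigma)^{2/3}$ gives the theorem.
\end{proof}

\section{Entropy and the approximate Markov property}\label{entropy}

In this section \emph{negligible}, written $\negl$, means at most $\ee^{-cB^2}$.
Let $\mathsf P_{e,k}$ be the law of $\Phi_{e,k}$. For a function $\phi$ on
edges, write $\phi_{\ge a}$ for its restriction to the edges $g\ge a$, and
$\zeta(x)=\phi(x+\hf)-\phi(x-\hf)$ for its spins. The main work is the following
one-step estimate.

\begin{proposition}\label{onestep}
If $(e,k)$ is a point within distance $B^{q/2}$ of a $B$-deep point, then
\[
 \sum_{\phi:\ \phi(e)=k,\ |\zeta(e+1/2)|\le B^2}
 \Big|\mathsf P_{e,k}(\phi)-\mu\big(\zeta(e+\hf)\mid\xi_{e+1}\big)\,
 \mathsf P_{e+1,\phi(e+1)}(\phi_{\ge e+1})\Big|\le\negl .
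\]
\end{proposition}

\subsection{The walk as a heat bath}\label{lift}
Let $v=\pm1$ be the direction of the last step. Put
\[
 \phi(g)=\ell(g)+1\quad(g>X),\qquad \phi(g)=\ell(g)+1-v\quad(g<X).
\]
The spins of $\phi$ are $\zeta=\eta+v\delta_X$. They are even except at the
origin. At time $\tau(e,k)$ we have $\phi_{\ge e}=\Phi_{e,k}$.

A step in direction $v$ leaves $\phi$ unchanged. A reversal at $x$ adds $2v$ to
$\phi$ on all edges to the left of $x$. Let
$\phi^x=\phi+2\cdot\mathbf 1_{(-\infty,x)}$, which has spins $\zeta-2\delta_x$.
By \eqref{rule}, a walk that arrives at $x$ in either of the states $(+,\phi)$
and $(-,\phi^x)$ leaves in one of these same two states, with probabilities
proportional to $\ee^{-H(\zeta)}$ and $\ee^{-H(\zeta-2\delta_x)}$.

Fix $(e,k)$ as in Proposition~\ref{onestep}. The \emph{window} consists of the
sites and edges within distance $B^{q/2}$ of $e$. All edges named below lie in
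it. A \emph{level restriction at $g$} is a condition $\phi(g)\in S$, where $S$
is a set of integers within distance $B^{q/2}$ of $k$. By \eqref{deep}, these
levels exceed $\ell_0$ by at least $B^q/2$ throughout the window.

We first remove the frozen variables. From the first time at which some edge of
the window has local time at least $k-2B^{q/2}$, let the walk use fresh uniform
variables at all sites of the window. By Lemma~\ref{apriori}, outside a
negligible event, all frozen variables in the window have been used by then. So
it suffices to treat the modified walk. Under any level restriction it obeys
\eqref{rule} in the window.

Let $\|\zeta\|$ be the largest absolute spin within distance $B^q$ of the deep
point. Applying Lemma~\ref{apriori} with $B,2B,4B,\dots$ gives the following.
\begin{enumerate}[label=(T)]
\item Sum any fixed power of $1+\|\zeta\|$ over the crossings in the window that
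satisfy a given level restriction. The expectation is at most a power of $B$,
and the contribution of crossings with $\|\zeta\|>C_*B$ is negligible.
\end{enumerate}

For $a\le g$, let $G^v_g[a](\phi_{\ge a})$ be the expected number of crossings
of $g$ in direction $v$ after which the state restricts to $\phi_{\ge a}$. Let
$\pi[a](\phi_{\ge a})$ be the $\mu$-probability of its spins between $a$ and the
last edge of the window, given the next $r$ spins. Put
$f^v_g[a]=G^v_g[a]/\pi[a]$. All these objects are considered under a level
restriction, imposed at an edge which is at or to the right of the edges and
sites under discussion. We have two exact identities:
\begin{gather}
 G^+_g[g]=G^-_g[g],\label{cut}\\
 f^+_{x+1/2}(\phi)=f^-_{x-1/2}(\phi^x)=
 \frac{\pi(\phi)f^+_{x-1/2}(\phi)+\pi(\phi^x)f^-_{x+1/2}(\phi^x)}
 {\pi(\phi)+\pi(\phi^x)}\qquad(x>a+r).\label{bath}
\end{gather}
In \eqref{bath} we omitted $[a]$; it restates the heat-bath property. For
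\eqref{cut}, pair each leftward crossing of $g$ with the next rightward one. The
restriction $\phi_{\ge g}$ does not change in between. The only crossing which
may be unpaired is the first one, and the level restriction excludes it.

Let $\psi(s,t)=s\log(s/t)-s+t$. For $x>a+r$ define the \emph{dissipation}
\[
 d_x[a]=\sum_\phi\pi[a](\phi)\Big(\psi\big(f^+_{x-1/2}[a],f^+_{x+1/2}[a]\big)
 +\psi\big(f^-_{x+1/2}[a],f^-_{x-1/2}[a]\big)\Big)(\phi).
\]
By convexity of $\psi$, it increases when $a$ decreases. By \eqref{bath}, each
arrival at $x$ contributes at most $C(1+\|\zeta\|)$ to it. So by (T) it is at
most a power of $B$, and states with a spin larger than $C_*B$ contribute a
negligible amount.

For $a<b$ write $\phi_{\ge a}=(u,w)$, where $u$ is the vector of spins between
$a$ and $b$, and $w=\phi_{\ge b}$. The \emph{conditional entropy} of a finite
measure $G$ is
\[
 \I_{a,b}(G)=\sum_{u,w}G(u,w)\log\frac{G(u,w)}{G(w)\,\mu(u\mid\xi_b)} .
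\]
It is nonnegative, homogeneous and subadditive in $G$. It is additive over
disjoint sets of $w$, and $\I_{a,b}=\I_{a,a'}+\I_{a',b}$ for $a<a'<b$. All
entropies below are finite, by Lemma~\ref{gibbs}(a) and the remark after
Lemma~\ref{apriori}.

\subsection{Dissipation controls entropy}
Let $m=\lceil C_0B^2\rceil$, with $C_0$ a large constant.

\begin{lemma}\label{local}
Let $a<b\le g$ and $a'=a-2m$. For $v=\pm$,
\[
 \I_{a,b}(G^v_g)\le\big(B(g-a)\big)^C\sum_{a'+r<x<g}d_x[a']+\negl,
\]
where $C$ does not depend on $q$.
\end{lemma}

\begin{proof}
Denote the sum by $\D$, put $a_1=a'+r$, and use the norm of $L^2(\pi[a_1])$. We
have $\psi(s,t)\ge(\sqrt s-\sqrt t)^2$, and the Hellinger distance decreases
under projections. So for $a_1<x<g$ the squared distance between
$\sqrt{f^v_{x-1/2}[a_1]}$ and $\sqrt{f^v_{x+1/2}[a_1]}$ is at most $d_x[a']$. By
\eqref{cut}, the function $F=\sqrt{f^v_{a_1}[a_1]}$ does not depend on $v$.
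Hence
\begin{equation}\label{transport}
 \Big\|\sqrt{f^v_{g'}[a_1]}-F\Big\|^2\le(g-a')\D
 \qquad(a_1\le g'\le g,\ v=\pm).
\end{equation}
Together with the first equality in \eqref{bath}, this gives, for $a_1+r<x<b$,
\[
 \sum_\phi\min\{\pi(\phi),\pi(\phi^x)\}\,(F(\phi)-F(\phi^x))^2\le4(g-a')\D .
\]

By Lemma~\ref{gibbs}(c), $F$ is within squared distance $(g-a')^C\D$ of its
conditional expectation $\bar F$ given $\xi_{a_1}$ and $\phi_{\ge b}$. Set
$\bar F$ equal to $0$ where $|\xi_{a_1}|$ or $|\xi_b|$ exceeds $C_*B$. By (T)
this has a negligible cost. By Lemma~\ref{gibbs}(b) and the choice of $m$, the
projection of $\bar F^2\pi[a_1]$ to $\phi_{\ge a}$ is within negligible total
variation of a measure of the form $\gamma(w)\mu(u\mid\xi_b)$.

Let $G=G_g^v[a]$. Replacing $\gamma(w)$ by $G(w)$ at most doubles the Hellinger
distance to $G$. Using \eqref{transport} again, we obtain
\[
 \sum_{u,w}\Big(\sqrt{G(u,w)}-\sqrt{G(w)\mu(u\mid\xi_b)}\Big)^2
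 \le(g-a')^C\D+\negl .
\]
Finally, $\psi(s,t)\le C(1+\log_+(s/t))(\sqrt s-\sqrt t)^2$. Here
$s/t\le1/\mu(u\mid\xi_b)$, whose logarithm is at most
$C\sum_{a<x<b+r}(1+\zeta(x)^2)$ by Lemma~\ref{gibbs}(a). When these spins are
bounded by $C_*B$, this is at most $C(b-a)B^2$. The sum of $s\log_+(s/t)$ over
the other states is negligible by (T).
\end{proof}

\subsection{The entropy balance}

\begin{lemma}\label{balance}
Let $b-a>2r$, and let $(b+r,k_1)$ and $(b+r,k_2)$ be points, with $k_1<k_2$
within distance $B^{q/2}$ of $k$. Then
\[
 \sum_{a+r<x<b}d_x[a]\le\I_{a,b}\big(G^+_{b+r};\,\phi(b+r)=k_1\big)
 +\sum_{v=\pm}\sum_{i=0}^r\Big(\I_{a-r,a}(G^v_{a+i})+\I_{b-r,b}(G^v_{b+i})\Big).
\]
Every term except the first one on the right is restricted to
$k_1<\phi(b+r)\le k_2$.
\end{lemma}

\begin{proof}
Consider the steps taken between the times $\tau(b+r,k_1)$ and $\tau(b+r,k_2)$.
To the left of $b+r$, these are the steps with $k_1<\phi(b+r)\le k_2$. At each
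site $x>a$ of the box they define incoming and outgoing measures, one for each
direction. Let $\Delta_x$ be the sum of $\I_{a,b}$ over the incoming measures
minus its sum over the outgoing ones.

The sum of $\Delta_x$ over $x>a$ telescopes. The two terms at the edge $a$
cancel by \eqref{cut}. What remains is the entropy at the initial time minus the
entropy at the final time. So $\sum_x\Delta_x$ is at most the first term on the
right. We now bound each $\Delta_x$ from below.

\emph{Sites $a+r<x<b$.} We have $\I_{a,b}(G)=\sum G\log(f[a]/f[b])$. For each
$w$ the terms containing $f[b]$ cancel, by \eqref{cut} at the edges $x\pm\hf$.
By \eqref{bath}, the other terms give $\Delta_x=d_x[a]$.

\emph{Sites $x>b+r$.} The transition probabilities depend only on $(v,w)$. The
step changes $(v,w)$ by a map which does not involve $u$, and it changes neither
$u$ nor $\xi_b$. By subadditivity, $\Delta_x\ge0$. This covers frozen steps and
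the end of the box.

\emph{Sites $b<x<b+r$.} Write $\I_{a,b}=\I_{a,b-r}+\I_{b-r,b}$. The first part
contributes a nonnegative amount, as in the previous case. So $-\Delta_x$ is at
most the sum of $\I_{b-r,b}$ over the outgoing measures.

\emph{Sites $a<x<a+r$.} Write $\I_{a,b}=\I_{a-r,b}-\I_{a-r,a}$. The first part
contributes $d_x[a-r]\ge0$. So $-\Delta_x$ is at most the sum of $\I_{a-r,a}$
over the incoming measures.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{onestep}]
Let $J=\lceil B^2\rceil$, and let $M\ll R$ be integers of the order of large
powers of $B$. For $1\le j\le J$ put $a_j=e-jM$, $b_j=e+jM$, and
\[
 \D_j=\sum_{a_j+r<x<b_j}d_x[a_j],
\]
where the term $x$ is restricted to $|\phi(x+\hf)-k|\le3jR$. We take
$R\ge B^2JM$. Then, at a negligible cost, a level restriction in a dissipation
can be moved to any other edge in $[a_J,b_J]$ to the right of the site, provided
that the set of levels is enlarged by $R/2$.

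Apply Lemma~\ref{balance} with
\[
 a\in[a_j-M/2,a_j],\quad b\in[b_j,b_j+M/2],\quad
 k-k_1,\ k_2-k\in[(3j+1)R,(3j+2)R].
\]
Its left side is at least $\D_j-\negl$. Bound each term on its right side by
Lemma~\ref{local}, increase each dissipation to $d_x[a_{j+1}]$, and average over
$a$, $b$ and $k_1$.

Different values of $k_1$ give disjoint level restrictions. The boundary terms
involve only sites within distance $3m$ of $a$ or $b$, with a coefficient at
most $B^C$. Therefore
\[
 \D_j\le\Big(\frac{(BJM)^C}{R}+\frac{B^C}{M}\Big)\D_{j+1}+\negl .
\]
Choose $M$, and then $R$, so that the bracket is at most $1/2$. Then fix $q$ so
large that $4JR\le B^{q/2}$. Since $\D_J$ is at most a power of $B$, iteration
shows that $\D_1$ is negligible.

Now restrict to $|\phi(e+1)-k|\le R$. The measures $G^+_e[e]$ and $G^+_{e+1}[e]$
are at negligible Hellinger distance. By Lemma~\ref{local},
$\I_{e,e+1}(G^+_{e+1})$ is negligible. Both measures have mass at most a power
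of $B$. By Pinsker's inequality, $G^+_e[e]$ is therefore within negligible total
variation of $\mu(\zeta(e+\hf)\mid\xi_{e+1})\,G^+_{e+1}[e+1]$. It remains to
note that the restriction of $G_g^+[g]$ to $\{\phi(g)=k'\}$ is
$\mathsf P_{g,k'}$.
\end{proof}

\subsection{Proof of Proposition~\ref{restart}}
We first continue $Z$ beyond $T$ to an edge at which its next spins are
independent of its height. At the edge $g$ we regard $Z$ as known up to $g+r$.

Starting from $T$, make up to $B^7$ consecutive attempts, each of length
$\lceil B^9\rceil$. Suppose that an attempt starts with $|\xi|\le C_*B$. By
Lemma~\ref{gibbs}(e) and extra randomness, we can declare it successful on a
part of the event in that lemma. We do this so that, given the past, it succeeds
and ends with the spins $\xi'$ with probability exactly
\begin{equation}\label{fresh}
 B^{-5}\mu(\xi')\,\mathbf 1\{|\xi'|\le C_*B\}.
\end{equation}
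We stop at the first success, and let $z'$ be the point reached. We abandon the
construction if any spin since $a$ exceeds $B^2$, if an attempt starts with
$|\xi|>C_*B$, or if all attempts fail. This has negligible probability. Until we
stop or abandon, Proposition~\ref{onestep} applies at the current point, and
after $T$ this point is within distance $B^{20}$ of $(T,Z(T))$.

Let $A_g$ be the event that we have neither stopped nor abandoned before $g$.
Define
\[
 \mathsf Q_g(\phi)=P\big(Z=\phi\text{ on }[a,g+r],\ A_g\big)\,
 \frac{\mathsf P_{g,\phi(g)}(\phi_{\ge g})}{\mu(\xi_g)} .
\]
Then $\mathsf Q_a=\mathsf P_{a,k}$. Split $\mathsf Q_g$ into three parts,
according to whether we stop, abandon or continue at $g$.

The sum of $P(Z=\phi\text{ on }[a,g+r])$ over the paths with given $\phi(g)$ and
$\xi_g$ is at most $\mu(\xi_g)$. By the Markov property of $\mu$, the total
variation between the continuing part and $\mathsf Q_{g+1}$ is therefore at most
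the sum, over the possible points $(g,k')$, of the errors in
Proposition~\ref{onestep}. There are at most $\ee^{3B}$ points altogether. So,
up to a negligible error, $\mathsf P_{a,k}$ dominates the sum of the stopped
parts.

In the stopped parts, the factor $\mu(\xi')$ in \eqref{fresh} cancels the
denominator. Under their sum, the continuation from $z'$, given $Z|_{[a,T]}$ and
$z'$, is thus distributed as $\mathsf P_{z'}$ restricted to $|\xi|\le C_*B$. By
Lemma~\ref{apriori} this restriction removes a negligible mass. So the sum of
the stopped parts has mass at least $1-\negl$, and it is within negligible total
variation of $\mathsf P_{a,k}$. This gives the coupling. \qed

\section{Absorption and reflection}\label{boundary}

In this section the box is $[-n^2,n^2]$ and $B=\log^2n$. The initial state
satisfies $|\eta_0|\le B/2$, and \emph{negligible} means $O(n^{-A})$ for every
$A$. We consider only edges at distance $O(n)$ from the origin, and we round
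heights to the correct parity without comment. Put
\[
 j_0=\fl{\log\log\log n},\qquad \varepsilon=\frac1{10q},\qquad
 K=2^{i_*}j_0\in[B^{11q},2B^{11q}),\quad i_*\in\mathbb N.
\]
A \emph{candidate} is a site $y\in\lceil\log n\rceil\Z$. For each candidate we
freeze the first $2j_0^2$ uniform variables at the sites $y-r,\dots,y$. By
Lemma~\ref{apriori}, outside a negligible event,
\begin{equation}\label{slope}
 \text{all curves starting at most $\ee^B$ above $\ell_0$ have increments
 bounded by $C_*B$.}
\end{equation}

\subsection{A dominating chain}
Define a process $Y$ starting from a point $z$ as follows. It follows a Gibbs
walk until the first edge $T$ at which it is not $B$-deep. Then it \emph{jumps}:
it equals $Y(T)+K^2$ on $(T,T+4K]$. From $T+4K$ it follows a new, independent
Gibbs walk, and so on.

By Proposition~\ref{restart}, \eqref{slope} and the monotonicity of curves,
there is a coupling in which $\Phi_z\le Y$ outside a negligible event. By
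Lemma~\ref{gibbs}(b) we may, at a negligible cost, take the increments of all
the pieces from one Gibbs walk $Z$. Then $Y-Z$ increases by $(1+o(1))K^2$ over
each jump and is constant otherwise. Apart from one jump near the origin, jumps
start within distance $B^q$ of $\ell_0$. Hence $Y$ stays within $CK^2$ of the
reflection of $Z$ on $\ell_0$.

\subsection{Traps}
Let $\ell_*=\ell_0(y-\hf)$. A candidate $y$ is a \emph{trap} if the following
hold.
\begin{enumerate}[label=(\roman*)]
\item $\eta_0(x)=0$ for $|x-y|\le j_0$, and
$|\eta_0(x)|\le\frac14|x-y|^\varepsilon$ for $|x-y|\le K$.
\item $|\ell_0(e)-\ell_*|\le\sqrt{y-e}$ for $0<y-e\le K+1$.
\item The frozen variables at $y-r,\dots,y$ are within $\ee^{-j_0^3}$ of $0$ or
$1$. They favor the steps right, left, right, left, \dots\ at each of
$y-r,\dots,y-1$, and left steps at $y$.
\end{enumerate}
By the choice of $K$, the second bound in (i) then holds for all $x$. A jump
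starting at $T$ \emph{meets a trap} if the first candidate $y\ge T+K+2B^{20}$ is
a trap.

Fix an edge $g_1>X_0$. Let $u(z)$ be the probability, given the frozen
variables, that $\Phi_z$ is alive at $g_1$. Below we count only jumps contained
in $(X_0,g_1)$ and at distance more than $2B^q$ from the origin.

\begin{lemma}\label{trap}
There are $\delta_n\to0$ and $p\ge K^{-C}$ with the following property. Suppose
that a jump from $(T,Y(T))$ to the point $z_*$ meets a trap. Then for every
point $z'$ within distance $B^{20}$ of $(T,Y(T))$,
\[
 u(z')-\delta_n\le(1-p)(u(z_*)-\delta_n)+\negl .
\]
\end{lemma}

\begin{proof}
For $0\le i\le i_*$ let $j_i=2^ij_0$, $e_i=y-\hf-j_i$ and
$z_i=(e_i,\ell_*+4\sqrt{j_i})$. By \eqref{slope} and (ii),
$u(z')\le u(z_{i_*})+\negl$. Also by \eqref{slope}, $u\le u_*:=u(z_*)+\negl$ at
all the points used below.

\emph{The smallest scale.} We show that $u(z_0)\to0$. The walk starts to the
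left of the trap. As long as the nearby gradients are $O(j_0^2)$, both steps
have probability at least $\ee^{-Cj_0^2}$. Then (iii) forces each of the first
$j_0^2$ excursions from $y-r-1$ to the right to go straight to $y$ and straight
back.

These excursions leave the gradients at $y-r,\dots,y-1$ equal to zero, and the
gradient at $y$ is not seen from the sites to the left of $y-r$. So, until the
excursions are completed, the walk on the left is the walk in a box with right
end $y-r$. Apply Lemma~\ref{apriori} in that box, with $j_0^\varepsilon$ in
place of $B$ and with $I$ the last $j_0$ interior sites. With probability
$1-o(1)$ the gradients in $I$ remain $O(j_0^\varepsilon)$. On that event $e_0$
is crossed at least $2j_0^2-Cj_0^{1+\varepsilon}$ times before the walk passes
$y$, so the curve from $z_0$ dies. Thus $u(z_0)\le\epsilon_0$ with
$\epsilon_0\to0$.

\emph{From one scale to the next.} Let $i\ge1$ and $B_i=j_i^\varepsilon$.
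Consider the points over $[e_i,e_{i-1}]$ whose height lies between
$\ell_*+2\sqrt{j_i}$ and $\ell_*+5\sqrt{j_i}$. They are $B_i$-deep. Indeed,
$B_i^q=j_i^{1/10}$, and (i) and (ii) control the initial state. The frozen sites
of the trap are at distance at least $j_i/3$. The other frozen sites are at
distance at least $\frac12\log n$ unless $j_i\ge\frac14\log n$, in which case
$B_i\ge4j_0^2$.

Run a Gibbs walk from $z_i$ until it leaves this strip or reaches the edge
$e_{i-1}-\lceil B_i^{20}\rceil$. By the invariance principle, with probability
at least a constant $c_1>0$, it reaches that edge inside the strip and below
$\ell_*+\frac52\sqrt{j_i}$. On this event the restarted curve passes below
$z_{i-1}$, up to an error $\epsilon_i=\ee^{-cB_i^2}$. This follows from
Proposition~\ref{restart} and Lemma~\ref{apriori}, both applied with $B_i$.
Otherwise we use the bound $u\le u_*$. Hence
\[
 u_*-u(z_i)\ge c_1\big(u_*-u(z_{i-1})\big)-\epsilon_i .
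\]
Iterating gives $u_*-u(z_{i_*})\ge c_1^{i_*}(u_*-\delta_n)$, where
$\delta_n=\sum_{i\ge0}c_1^{-i}\epsilon_i\to0$. Take $p=c_1^{i_*}$.
\end{proof}

Let $N$ be the number of jumps of $Y$ that meet traps before $g_1$. Apply
Proposition~\ref{restart} to each piece of $Y$, Lemma~\ref{trap} to the jumps
that meet traps, and monotonicity to the other jumps. Averaging over the frozen
variables, we get
\begin{equation}\label{alive}
 P(\Phi_z\text{ is alive at }g_1)\le E\big[(1-p)^N\big]+o(1).
\end{equation}

\subsection{Good intervals}
Let $\mathcal J$ be an interval of edges at distance more than $2B^q$ from the
origin. Consider the event that $Y$ makes at least $n^{1/10}$ jumps inside
$\mathcal J$, but fewer than $n^{1/20}$ of them meet traps. We call $\mathcal J$
\emph{good} for $\ell_0$ if this event has probability at most $1/n$ for every
starting point over $\mathcal J$ which is at most $n$ above $\ell_0$. The
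probability is over $Y$ and the frozen variables.

\begin{lemma}\label{good}
For large $n$, an interval on which $\ell_0$ vanishes is good. For the walk
started from the zero state and each $z\in\mathcal Z$, the following holds
outside a negligible event. Every interval to the right of $X_{\tau_z^n}$, at
distance more than $2B^q$ from the origin, on which $\ell_{\tau^n_z}\ge B^q$, is
good for $\ell_{\tau_z^n}$.
\end{lemma}

\begin{proof}
Condition (iii) has probability $\ee^{-Cj_0^5}=n^{-o(1)}$, independently for
different candidates. This proves the first claim.

Now let $\ell_0$ itself be a Gibbs walk. Then (i) and (ii) have probability
$n^{-o(1)}$. To see this, require the spins within distance $j_0$ of $y$ to
vanish, at a cost $\ee^{-Cj_0}$. Then consider the dyadic blocks of distances
$(j,2j]$ on either side of $y$. In each, require that the path stay within
$\sqrt j$ of $\ell_*$, end within $\frac12\sqrt j$ of it, have spins at most
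$\frac14j^\varepsilon$, and end with $r$ zero spins. By
Lemma~\ref{gibbs}(a,b,d), each block has conditional probability at least $c$.
There are $O(\log K)$ blocks.

Reveal $\ell_0$ and $Y$ together from left to right. The stretch examined at a
jump begins at least $B^{20}$ beyond what has been revealed. By
Lemma~\ref{gibbs}(b), outside a negligible event, each jump meets a trap with
conditional probability at least $n^{-o(1)}$. So the event in the definition of
a good interval has negligible probability when $\ell_0$ is averaged as well. By
Markov's inequality and a union bound over starting points, an interval is good
for a Gibbs walk outside a negligible event.

Finally, on an interval as in the lemma, $\ell_{\tau_z^n}+1$ is the beginning of
the curve from some point, and it consists of $B$-deep points for the zero
state. Apply Proposition~\ref{restart} to each of the polynomially many possible
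starting points and lengths.
\end{proof}

\subsection{Proof of Theorem~\ref{RK}}
Consider a sequence of initial states with $|\eta_0|\le B/2$. Call it
\emph{regular} if the following conditions and their mirror images hold.
\begin{enumerate}[label=(R\arabic*)]
\item $X_0/n\to x_0$, and the rescaled $\ell_0$ converges uniformly to a
continuous, compactly supported function $\lambda\ge0$.
\item Every nonzero $y>x_0$ with $\lambda(y)>0$, and Lebesgue-almost every
$y>x_0$ with $\lambda(y)=0$, has a neighborhood whose dilation by $n$ is good
for all large $n$.
\item A $(\lambda,x_0)$-line started to the left of $x_0$ is almost surely
strictly above $\lambda$ at $x_0$.
\end{enumerate}
We claim that, for a regular sequence, the curves from points converging to
$z=(x,h)$ with $h>\lambda(x)$ converge to the $(\lambda,x_0)$-line from $z$.
Moreover, the edges where they die converge jointly to its absorption point.

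\emph{Step 1: the case $x\ge x_0$.} Ignore the origin for the moment. The curve
equals $Z$ up to the first jump of $Y$. The walk $Z$ converges to $W$, and the
location of the jump converges to the point $y_*$ where $W$ first meets
$\lambda$.

For fixed $y$, the minimum of $W-\lambda$ on $[x,y]$ has no atom at $0$. Indeed,
adding different linear drifts to $W$ turns this event into disjoint events, and
it preserves null sets. So $W$ goes strictly below $\lambda$ immediately after
$y_*$. Consequently, with probability tending to one, $Y$ makes more than
$n^{1/10}+1$ jumps in any given neighborhood of $y_*$.

Almost surely $y_*\ne0$. If $\lambda(y_*)=0$, then $y_*$ is the hitting time of
$0$ by $W$, which has a density. So (R2) applies at $y_*$. On $\{y_*<y\}$ we
therefore have $N\ge n^{1/20}$ with probability tending to one, where $g_1$ is
an edge nearest to $yn$. By \eqref{alive},
\[
 \limsup_{n\to\infty}P(\text{the curve is alive at }yn)\le P(y_*\ge y).
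\]
The curve is alive up to the first jump, so it dies within distance $o(n)$ of
that jump, in probability. In between it lies between $\ell_0$ and $Y$. This
proves the claim away from the origin.

To pass the origin, use Proposition~\ref{restart} and \eqref{slope}. The
continuation is stochastically between two curves that start just to the right
of $2B^q$, at heights differing by $o(\sqrt n)$. These two curves and their
death points have the same limit law, so the continuation has it too.

\emph{Step 2: the case $x<x_0$.} We first check tightness. Take a grid with mesh
$(\gamma n,\delta\sqrt n)$, with extra columns at the starting edge and on both
sides of the non-deep zone around the origin. Consider the grid points of
bounded rescaled height which are at least $\delta\sqrt n$ above $\ell_0$. If
$\gamma$ is small enough in terms of $\delta$, then with probability close to
one all their curves move by at most $\delta\sqrt n/2$ before the next column.
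This follows from Proposition~\ref{restart} and the invariance principle. In
each cell our curve lies between two of these curves, or between one of them and
$\ell_0$. It is bounded by $Y$, and \eqref{slope} controls it near the origin.
So it is tight, with continuous limits.

Next, dominate the curve by $Y$ up to $X_0$, force a jump there, and dominate
the rest by an independent curve from the end of that jump. By (R3) and Step 1,
the dominating process converges to the $(\lambda,x_0)$-line from $z$, together
with its death point. So every limit of our curve is stochastically below this
line.

To prove equality, take $z'=(y,h')$ with $y>x$ and $h'>\lambda(y)$. One of the
two corresponding points is visited first. So exactly one of the following
happens: the profile at $z$ is at least $h'$ at $y$, or the profile at $z'$ is
at least $h$ at $x$. Let $x_*$ be the point of $[x,y]$ nearest to $x_0$, and put
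\[
 A=\max\Big\{h-W(x),\sup_{[x,x_*]}(\lambda-W)\Big\},\qquad
 A'=\max\Big\{h'-W(y),\sup_{[x_*,y]}(\lambda-W)\Big\}.
\]
The rightward line from $z$ driven by $W$ passes above $z'$ exactly when $A>A'$.
The leftward line from $z'$, driven by the time reversal of $W$, passes above
$z$ exactly when $A'>A$.

By the domination and its mirror image, the probabilities of our two
complementary events have upper limits at most $P(A>A')$ and $P(A'>A)$. These
add up to at most one, so both bounds are attained. Hence every limit has the
one-dimensional distributions of the line that dominates it, and so it equals
that line. The death point is bounded above by that of the dominating process,
and below by uniform convergence. This proves the claim.

\emph{Step 3: regularity.} The zero state is regular by Lemma~\ref{good}. The
claim and its mirror image give Theorem~\ref{RK} for $z_0=o$, including
tightness and the convergence of the supports.

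Now let $z_0\in\mathcal Z$, and take a Skorokhod representation of the states at
the times $\tau^n_{z_0}$. We check that they are almost surely regular. The
gradient bound follows from Lemma~\ref{apriori}, applied with $\log^{3/2}n$, and
(R1) is clear. By the case $z_0=o$, the zeros of $\Lambda_{z_0}$ between its two
absorption points have Lebesgue measure zero. Near any point beyond them, the
discrete profile eventually vanishes. So (R2) follows from Lemma~\ref{good}.
Near $x_0$ each half of $\Lambda_{z_0}$ is a Brownian motion. Hence
$\Lambda_{z_0}-W$ almost surely has no one-sided local maximum at $x_0$, which
gives (R3).

By the Markov property of $(X_t,\ell_t)$ at $\tau^n_{z_0}$, the claim gives the
limit of the conditional law, given the whole past, of each half of
$\Lambda^n_z$ and of the corresponding extreme position. This proves
Theorem~\ref{RK}. \qed

\appendix

\section{Estimates on the Gibbs measure}\label{appA}

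Let $H_0$ be the energy built from $V_0$. For any two configurations,
\begin{equation}\label{hess}
 \nabla H_0(\zeta)-\nabla H_0(\zeta')=\mathsf A(\zeta-\zeta'),
\end{equation}
where the averaged Hessian $\mathsf A$ is symmetric, has range $r$, and has its
spectrum in $[c,C]$. By a Neumann series (see \cite{DMS}), each principal
submatrix satisfies
\begin{equation}\label{decay}
 |\mathsf A_I^{-1}(x,y)|\le C\ee^{-c|x-y|}.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{gibbs}]
\emph{Parts (a), (b) and (d).} Let $\mathsf T(\xi,\xi')=\ee^{-V(s)}$ if $\xi$
and $\xi'$ are the first and last $r$ entries of $s\in(2\Z)^{r+1}$, and
$\mathsf T(\xi,\xi')=0$ otherwise. Since $c|s|^2-C\le V(s)\le C|s|^2+C$, this
operator is Hilbert--Schmidt. All entries of $\mathsf T^r$ are positive. By
Jentzsch's theorem, after adding a constant to $V$,
\[
 \|\mathsf T^m-\mathsf r\otimes\mathsf l\|\le C\ee^{-cm}
\]
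for positive right and left eigenvectors $\mathsf r,\mathsf l$. The eigenvector
equations show that both lie between $\ee^{-C-C|\xi|^2}$ and $C\ee^{-c|\xi|^2}$.

Let $\mu$ be the stationary Markov chain with kernel
$\mathsf T(\xi,\xi')\mathsf r(\xi')/\mathsf r(\xi)$. Writing the conditional
laws as products of $\mathsf T$ gives (a) and (b). For uniqueness, note that
$\mu_I^\xi\to\mu$ as $I\uparrow\Z$, uniformly over bounded $\xi$.

The cycles between visits of $\xi_e$ to $0$ are i.i.d., and their lengths and
sums have all moments. This gives the invariance principle. Conditioning on all
spins outside $(r+1)\Z$ makes the remaining ones independent and nondegenerate,
so $\sigma^2>0$.

\emph{Part (e).} Let $m_0=\lceil CB^2\rceil$. Given $\xi_e=\xi$, with
probability at least $c$ we have $\xi_{e+m_0}=0$ and all spins in between are at
most $B^2$. This follows from (a) and (b). The same holds backwards from
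$\xi_{e+m}=\xi'$. The two end pieces have a total sum $O(B^4)=o(\sqrt m)$.

The pair (length, sum) of a cycle takes the values $(1,0)$, $(r+1,\pm2)$,
$(r+1,4)$ and $(r+2,0)$ with positive probability. So it is strongly aperiodic
on $\Z\times2\Z$. By the local limit theorem for i.i.d.\ vectors, the middle
piece goes from $0$ to $0$ with a prescribed even sum of size $o(\sqrt m)$ with
probability at least $c/\sqrt m$. It contains a spin larger than $B^2$ with
probability at most $\ee^{-cB^4}$. Multiplying the three pieces gives the lower
bound $cB^{-9/2}\mu(\xi')$.

\emph{Part (c).} Let $\zeta_*\in\R^I$ minimize $H_0$ given the boundary spins,
and put $y=\zeta-\zeta_*$. The function $Q(y)=H_0(\zeta)-H_0(\zeta_*)$ is
uniformly convex and vanishes at its minimum $y=0$.

Suppose first that $|I|$ is bounded. Then $\mu_I^\xi$ is comparable to
$\ee^{-Q}$. Outside a fixed ball, some move of one spin by $\pm2$ lowers $Q$ by
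at least $1$. Following such moves, and then a bounded path inside the ball,
joins each $y$ to one fixed state. Apply the Cauchy--Schwarz inequality along
this path, giving the step from $y'$ the weight $\ee^{(Q(y)-Q(y'))/2}$. The sum
of the inverse weights along a path is bounded. Only polynomially many $y$ reach
a given $y'$ in $j$ steps, so the sum of $\ee^{-(Q(y)-Q(y'))/2}$ over the paths
through $y'$ is bounded too. This proves (c) for bounded $|I|$, uniformly in
$\xi$.

For general $I$ we use bisection, as in \cite{Mart}. By \eqref{hess} and
\eqref{decay}, conditioning on the spins outside a subinterval moves the
minimizer by a vector which decays exponentially away from the ends of the
subinterval. Conditioning outside $[x-J,x+J]$ gives
$E[y(x)^2]\le C_J+C\ee^{-cJ}\max_{x'}E[y(x')^2]$. Hence $E[y(x)^2]\le C$,
uniformly in $I$ and $\xi$.

Write $I=I_1\cup I_2$, with two intervals of nearly equal length which overlap
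in $J$ sites. Let $u$ consist of the $r$ coordinates of $y$ in $I\setminus I_2$
next to $I_2$, and define $u'$ in the same way from $I_1$. Then
$E[|u'|^2\mid u]\le C+C\ee^{-cJ}|u|^2$, and symmetrically. For bounded $u$, the
vector $u'$ takes the value nearest to $0$ with probability bounded below.

For a large fixed $J$, the reversible chain $u\to u'\to u$ therefore satisfies
the drift and minorization conditions with uniform constants. It has a uniform
geometric rate of convergence \cite{HM}, and hence a uniform spectral gap
\cite{RR}. By the Markov property, the maximal correlation between the spins in
$I\setminus I_1$ and those in $I\setminus I_2$ is at most $1-c$. Thus
$\Var(F)\le C\,E[\Var_{I_1}(F)+\Var_{I_2}(F)]$. Each bisection costs a constant
factor, and $O(\log|I|)$ bisections prove (c).
\end{proof}

\section{Proof of the gradient bound}\label{appB}

We use the spins $\zeta=\eta+v\delta_X$ of Section~\ref{lift}, with $v=+1$ at
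time $0$, and set them to zero at non-interior sites. Put
$D_t(x)=\partial_xH_0(\zeta_t)$ at interior sites and $D_t(x)=0$ at the ends.
Write $D_t=D_t(X_t)$ and $\|\zeta\|_x=\max_{|y-x|\le r}|\zeta(y)|$. For a large
constant $M$ let $\chi_x(y)=\ee^{-|y-x|/M}$.

A step lowers a modified energy by about $|D_t|$. The following deterministic
lemma converts this dissipation into a bound on the spins that the walk sees.

\begin{lemma}\label{convert}
There is $C_1$ such that, for all large $M$, every $\chi=\chi_x$, and every
nearest-neighbor path in a box,
\[
 \sum_{t_0\le t<t_1}\chi(X_t)^2\|\zeta_t\|_{X_t}\le
 C_1\sum_{t_0\le t<t_1}\chi(X_t)^2(|D_t|+1)
 +C_1\sum_y\chi(y)^2\zeta_{t_1}(y)^2 .
\]
\end{lemma}

\begin{proof}
Fix $\vartheta>1$ so close to $1$ that
$\langle\rho^2w,\mathsf Aw\rangle\ge c\|\rho w\|^2$ for every matrix $\mathsf A$
in \eqref{hess} and every weight $\rho(y)=\vartheta^{-3|y-y_0|}$.

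\emph{Claim.} Given $J$ and $\delta$, there are $\epsilon$, $J'$ and $m_0$ with
the following property. Suppose that during some period each edge $e$ is crossed
$N(e)$ times, that $m=N(e_*)\ge m_0$, and that
\[
 N(e)\le m\vartheta^{|e-e_*|}\ \text{ for all }e,\qquad
 \sum_{t:\,|X_t-e_*|\le J'}|D_t|\le\epsilon m^2 .
\]
Then throughout the period, at all sites $y$ within distance $2J$ of $e_*$, we
have $|D_t(y)|\le\delta m$, and $\zeta_t(y)$ changes by at most $\delta m$.

Suppose not, and take counterexamples with $\epsilon\to0$ and $J',m\to\infty$,
centered at $e_*$. Let $N_t(e)$ count the crossings so far, and use
$m^{-1}\sum_e\vartheta^{-2|e-e_*|}N_t(e)$ as the clock. Its range is bounded. On
this clock $N_t(e)/m$ is Lipschitz with constant $\vartheta^{2|e-e_*|}$, and
similar bounds hold for $\zeta_t(y)/m$ and $D_t(y)/m$. Along a subsequence the
increments of all these functions converge, and the initial values of $D(y)/m$
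converge in $[-\infty,\infty]$.

In the limit, the integral of $|D(y)|$ against the visits to $y$ vanishes. At
almost every time, therefore, either $\dot\zeta(y)=0$ or $D(y)=0$, and in the
latter case $\dot D(y)=0$ almost everywhere. So $\dot\zeta(y)\dot D(y)=0$ for
all $y$. On the other hand, \eqref{hess} and the choice of $\vartheta$ give
$\sum\rho^2\dot\zeta\dot D\ge c\sum\rho^2\dot\zeta^2$, by dominated convergence.
Hence $\dot\zeta=0$. Then all edges are crossed equally often, every site is
visited, and $D$ is constant in time. So $D=0$. This contradiction proves the
claim.

Fix a site $y$. For a period let $\Psi_y$ be the sum of $\|\zeta_t\|_y$ over the
visits to $y$. Divide $[t_0,t_1)$ into periods as follows. At the start of a
period put $m'=\max\{\|\zeta\|_y/C_2,m_0\}$. End the period when
$\max_e\vartheta^{-|e-y|}N(e)$ reaches $m'$.

If $m'=m_0$, then $\Psi_y$ is at most $Cm_0$ times the number of visits to $y$.
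Otherwise $\Psi_y\le Cm'^2$, and for a large fixed $C_2$ the quantity
$\|\zeta\|_y$ changes by at most a half during the period. So an unfinished last
period contributes at most $C\|\zeta_{t_1}\|_y^2$.

For a finished period let $e_*$ attain the maximum. The growth condition of the
claim holds. If its other condition fails, then
$\Psi_y\le C\sum_t\vartheta^{-2|X_t-y|}|D_t|$. If it holds and $\delta$ is
small, then $N(e)$ is nearly constant around $e_*$. So $e_*$ is adjacent to $y$,
$m\asymp m'$, and the sites $y\pm J$ of the box are visited at least $m/2$
times. By \eqref{hess} with $\zeta'=0$, and by \eqref{decay},
\[
 \|\zeta\|_y\le C(1+\delta m)+C\ee^{-cJ}\max_\pm\|\zeta\|_{y\pm J},
\]
where only interior sites $y\pm J$ are counted. One of them thus has
$\|\zeta\|_{y\pm J}\ge c\,\ee^{cJ}m'$ throughout the period. For a large fixed
$J$, and $\delta$ small in terms of $J$, we get
$\Psi_y\le\frac1{10}(\Psi_{y-J}+\Psi_{y+J})$.

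Sum these bounds over the periods, multiply by $\chi(y)^2$, and sum over $y$.
For large $M$ the terms $\Psi_{y\pm J}$ are absorbed by the left side.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{apriori}]
Add a constant so that $V_0(s)\ge c|s|^2$. With $e=X-v/2$ the last edge crossed,
put
\[
 E_x=\sum_y\chi_x(y)^2V_0(\zeta(y),\dots,\zeta(y+r)),\qquad
 F_x=\sum_y\chi_x(y)^2\operatorname{sgn}(e-y)D(y).
\]
A reversal changes $E_x$, and it changes $F_x$ by $O(\chi_x(X)^2)$. A step in
direction $v$ changes only one sign in $F_x$. In both cases, a step $s_t=\pm1$
changes $E_x+F_x$ by
\begin{equation}\label{incr}
 \chi_x(X_t)^2\big(2s_tD_t+O(1)+O(\|\zeta_t\|_{X_t}/M)\big),
\end{equation}
with constants independent of $M$. Fix $M$ large in terms of these constants and
$C_1$, and let $\theta=\ee^{1/(2M)}$. Note that $|F_x|\le E_x/4+C$.

Fix $x_0\in I$ and $k=\lceil\ee^{3B}\rceil$. Put $K_x=B^2\theta^{2|x-x_0|}$ and
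$R_x=C_3K_x$, where $C_3$ is a large constant. Initially $E_x\le CK_x$. We show
that, with probability at least $1-\ee^{-cB^2}$, we have $E_x\le R_x$ for all
interior $x$ until the edge $x_0+\hf$ has been crossed $k$ times. A union bound
over $x_0\in I$ then gives the lemma. Indeed, while the spins in $I$ are $O(B)$,
the numbers of crossings of its edges differ by at most $CB\ee^B$.

For a step obeying the rule, $s_tD_t>0$ has probability at most
$C\ee^{-2|D_t|}$. So, for a large $C$, the exponential of
\[
 \hf\sum_t\chi_x(X_t)^2(2s_tD_t+|D_t|-C),
\]
summed over such steps, is a supermartingale. Start it at time $0$ and at each
of the first $k+C\sqrt{R_x}$ crossings of $x+\hf$. By the maximal inequality and
a union bound, with probability at least $1-\ee^{-cB^2}$, none of these sums
ever exceeds $K_x$, for any $x$. We work on this event.

Suppose that $t_1$ is the first time at which $E_x>R_x$ for some $x$, and that
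it comes no later than the $k$-th crossing of $x_0+\hf$. Up to $t_1$ we have
$|\zeta(y)|\le C\sqrt{R_y}$ for all $y$. So $x+\hf$ has been crossed at most
$k+C\sqrt{R_x}$ times, and the steps disobeying the rule contribute at most
$C\sqrt{K_xR_x}$ to the sums above.

Let $t_0$ be $0$ or a time at which $x+\hf$ is crossed, and let $N$ be the
number of its crossings in $(t_0,t_1]$. Then
$\sum_{t_0\le t<t_1}\chi_x(X_t)^2\le C(N+\sqrt{R_x})$. Sum \eqref{incr} and use
Lemma~\ref{convert} to absorb its last term. We get
\[
 R_x+\sum_{t_0\le t<t_1}\chi_x(X_t)^2\|\zeta_t\|_{X_t}
 \le C_4\big(E_x(t_0)+\sqrt{K_xR_x}+N\big),
\]
where $C_4$ does not depend on $C_3$. Let $t_0$ be the last such time with
$E_x(t_0)\le R_x/(4C_4)$. For large $C_3$ it exists, and
\begin{equation}\label{last}
 \hf R_x+\sum_{t_0\le t<t_1}\chi_x(X_t)^2\|\zeta_t\|_{X_t}\le C_4N .
\end{equation}
In particular, $N\ge cR_x$.

At each later crossing of $x+\hf$ we have $E_x>R_x/(4C_4)$. The sites at
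distance more than $J$ from $x$ contribute at most $CR_x\ee^{-J/M}$ to $E_x$. So
some site $y$ within a bounded distance of $x$ has $|\zeta(y)|\ge c\sqrt{R_x}$.
During the next $C\sqrt{R_x}$ crossings of $x+\hf$, this site is visited at
least $\frac c4\sqrt{R_x}$ times. Its spin changes by at most $2$ per visit.
Each such group of crossings therefore adds at least $c'R_x$ to the sum in
\eqref{last}. So that sum is at least $c''\sqrt{R_x}\,N$, which contradicts
\eqref{last} when $B$ is large.
\end{proof}

\end{document}
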